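\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ev}{ev}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\title{A singular-value criterion for single commutators of compact operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu proved that every compact operator $T$ is a commutator of two compact operators. We determine how compact the factors can be. We define an explicit sequence $\rho(T)$ from the singular values and partial traces of $T$. For doubling weights $\alpha,\beta$, we prove that $T=[A,B]$ with $s_n(A)=O(\alpha(n))$ and $s_n(B)=O(\beta(n))$ if and only if $\rho_n(T)=O(\alpha(n)\beta(n))$. This characterizes the single commutators for every pair of Schatten classes, and more generally for every pair of quasi-Banach ideals. It also shows that every finite sum of such commutators is a sum of two.
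\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a separable infinite-dimensional complex Hilbert space. For a bounded operator $X$, let $s_n(X)=\inf\{\|X-F\|:\operatorname{rank}F<n\}$. Let $\Sp_p$ denote the Schatten class, with $\Sp_\infty=B(H)$. Exponents $p,q,r$ are always related by $1/r=1/p+1/q$.

\subsection*{Known results}
Pearcy and Topping \cite{PT} asked whether every compact operator is a commutator of compact operators, and posed similar questions for Schatten classes. Anderson \cite{An} treated compact operators with an infinite-dimensional reducing null space. The best results to date are as follows.

\begin{itemize}
\item Liu \cite{Liu} proved that every compact $T$ equals $[A,B]$ with $A,B$ compact and $\|A\|,\|B\|\le c\|T\|^{1/2}$. His proof uses the matrix theorem of Shen, Wang and Zhi \cite{SWZ}.
\item Liu and Yang \cite{LY} proved that, for $r>2$ and finite $p,q$, every $T\in\Sp_r$ equals $[A,B]$ with $A\in\Sp_p$ and $B\in\Sp_q$. They give explicit norm bounds.
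\item This fails for $r\le2$. In that range L.~G.~Brown \cite{Br} showed that a finite-rank commutator $[A,B]$ with $A\in\Sp_p$, $B\in\Sp_q$ has trace zero. Versions of the results of Anderson and Brown for general ideals appear in \cite[Section~7]{DFWW}.
\item \emph{Finite sums} of commutators were characterized by Kalton \cite{Ka} for Hilbert--Schmidt factors, following Weiss \cite{We}, and by Dykema, Figiel, Weiss and Wodzicki \cite{DFWW} for all ideals.
\end{itemize}

See \cite{BPW} for more history. These results leave open which operators are single commutators when $r\le2$, and how fast the singular values of the factors of a given $T$ can decay.

\subsection*{The main theorem}
Let $T$ be compact, and fix any Schmidt expansion $T=\sum_k s_k(T)u_kv_k^*$. Let $T_n$ be the sum of its first $n$ terms, and put $\tau_n(T)=\Tr T_n$. Define the nonincreasing sequence
\begin{equation}\label{eq:rho}
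\rho_N(T)=s_N(T)+\sup_{\substack{n,L\in\N\\ nL^2\ge N}}\ \frac1L\left(\frac{|\tau_n(T)|}{n}-e^{L}s_{n+1}(T)\right)_+ .
\end{equation}

\begin{theorem}\label{thm:main}
Let $\alpha,\beta:[1,\infty)\to(0,\infty)$ be nonincreasing and put $\gamma=\alpha\beta$. Assume that $\gamma(t)\to0$ and that $t^\kappa\gamma(t)$ is nondecreasing for some $\kappa\ge1$. There is a constant $C$, depending only on $\kappa$, such that the following hold for every compact $T$ on $H$.
\begin{enumerate}
\item[(i)] If $\rho_N(T)\le\gamma(N)$ for all $N$, then $T=[A,B]$ with $s_n(A)\le C\alpha(n)$ and $s_n(B)\le C\beta(n)$ for all $n$.
\item[(ii)] If $T=[A,B]$ with $s_n(A)\le\alpha(n)$ and $s_n(B)\le\beta(n)$ for all $n$, then $\rho_N(T)\le C\gamma(N)$ for all $N$.
\end{enumerate}
\end{theorem}

The first consequence extends Liu's norm bound to all singular values.

\begin{corollary}\label{cor:all}
Let $T$ be compact, let $0\le\theta\le1$, and put $\hat s_n=\max_{k\le n}\sqrt{k/n}\,s_k(T)$. Then $T=[A,B]$ with
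\[
s_n(A)\le C\hat s_n^{\,\theta},\qquad s_n(B)\le C\hat s_n^{\,1-\theta}\qquad(n\ge1),
\]
where $C$ is an absolute constant.
\end{corollary}

Since $\hat s_1=\|T\|$ and $\hat s_n\to0$, the case $\theta=1/2$ contains Liu's theorem. Since $\hat s\in\ell^r$ whenever $T\in\Sp_r$ and $r>2$, the corollary also contains the theorem of Liu and Yang, except for their explicit constants. It includes the endpoint: if $s_n(T)=O(n^{-1/2})$, both factors can have singular values $O(n^{-1/4})$.

\begin{corollary}\label{cor:schatten}
Let $0<p,q\le\infty$ and $r<\infty$. A compact operator $T$ equals $[A,B]$ with $A\in\Sp_p$, $B\in\Sp_q$ if and only if $\rho(T)\in\ell^r$. With constants depending only on $r$,
\[
\inf\{\|A\|_p\|B\|_q:T=[A,B]\}\asymp\|\rho(T)\|_{\ell^r}.
\]
\end{corollary}

A \emph{quasi-Banach ideal} is a nonzero proper ideal of $B(H)$ that is complete in a quasi-norm satisfying $\|UXV\|_{\mathcal I}\le\|U\|\|X\|_{\mathcal I}\|V\|$.

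\begin{corollary}\label{cor:ideals}
Let $\mathcal I$ be a quasi-Banach ideal, and let $\mathcal J$ be a quasi-Banach ideal or $B(H)$. Then
\[
\{[A,B]:A\in\mathcal I,\ B\in\mathcal J\}=\{T\text{ compact}:\diag\rho(T)\in\mathcal{IJ}\}.
\]
Every finite sum of such commutators is a sum of two.
\end{corollary}

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item[(a)] Suppose that $\log(1/s_n(T))\asymp n^\theta$ for large $n$, where $\theta>0$, and that $\Tr T\ne0$. Then $T=[A,B]$ with $A\in\Sp_p$, $B\in\Sp_q$ if and only if $r>(1+2\theta)/(1+\theta)$. For example, $\diag(2^{-n})$ is a commutator of two operators in $\Sp_p$ exactly when $p>3$.
\item[(b)] A sum of two commutators of Hilbert--Schmidt operators need not be a commutator of Hilbert--Schmidt operators.
\end{enumerate}
\end{corollary}

\subsection*{Method and credit}
Part (ii) is proved in Section~\ref{sec:nec}. The scale $nL^2$ comes from the dimension count behind Brown's theorem. We make that count stable under perturbations of infinite rank by using determinants of multiplicative commutators, in the spirit of Pincus and of Helton and Howe \cite{HH}.

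For part (i), Sections~\ref{sec:chains} and~\ref{sec:model} build a commutator with nearly the same partial traces as $T$. It takes the place of Anderson's construction. Section~\ref{sec:stable} deduces the result for $T\oplus0$, using a decomposition from \cite{DFWW} that we reprove with uniform constants. Section~\ref{sec:remove} removes the zero summand. The use of a similarity and of Sylvester equations there follows \cite{Liu,LY}, and the choice of resolvent points is that of \cite{LY}. We do not use the theorem of \cite{SWZ}.

\section{Conventions}

Fix $\alpha,\beta,\gamma,\kappa$ as in Theorem~\ref{thm:main}. Each $\omega\in\{\alpha,\beta,\gamma\}$ satisfies
\begin{equation}\label{eq:doubling}
\omega(y)\le\omega(x)\le(y/x)^\kappa\omega(y)\qquad(1\le x\le y).
\end{equation}
Until Section~\ref{sec:cor}, the letter $C$ denotes constants that depend only on $\kappa$ and may change from line to line. When $C$ occurs in a hypothesis, the constants in the conclusion may depend on it. We write $X=O(\omega)$ if $s_n(X)\le C\omega(n)$ for all $n$.

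We use the following elementary facts.
\begin{enumerate}
\item[(F1)] The sum or direct sum of two $O(\omega)$ operators is $O(\omega)$. A product of an $O(\alpha)$ operator and an $O(\beta)$ operator is $O(\gamma)$. This follows from \eqref{eq:doubling} and the inequalities $s_{m+n-1}(X+Y)\le s_m(X)+s_n(Y)$ and $s_{m+n-1}(XY)\le s_m(X)s_n(Y)$.
\item[(F2)] If $\|X\|\le C\omega(1)$, and for each $N$ at most $CN$ singular values of $X$ exceed $C\omega(N)$, then $X=O(\omega)$.
\item[(F3)] If $s_n(X_k)\le2^{-\kappa k}\omega(n)$ for $k\ge0$, then $\bigoplus_kX_k=O(\omega)$. Indeed, $s_n(X_k)>\omega(N)$ forces $n<2^{-k}N$.
\item[(F4)] If $F,F'$ have rank at most $n$, then $|\Tr F-\Tr F'|\le2n\|F-F'\|$.
\end{enumerate}

If $\rho_N(T)\le\gamma(N)$ for all $N$, then for all $n,L\in\N$,
\begin{equation}\label{eq:crit}
s_n(T)\le\gamma(n),\qquad |\tau_n(T)|\le n\bigl(L\gamma(nL^2)+e^Ls_{n+1}(T)\bigr).
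\end{equation}
The converse holds with some room.

\begin{lemma}\label{lem:crit}
Let $K\ge1$. Suppose that for all $n$ and all $L\in\{1,2,4,\dots\}$,
\[
s_n(T)\le K\gamma(n),\qquad |\tau_n(T)|\le Kn\bigl(L\gamma(nL^2)+e^{KL}s_{n+1}(T)\bigr).
\]
Then $\rho_N(T)\le C(K,\kappa)\gamma(N)$ for all $N$.
\end{lemma}

\begin{proof}
The case $L=1$ bounds $|\tau_n(T)|/n$ by a constant times $\gamma(n)$. By \eqref{eq:doubling}, this handles the terms of \eqref{eq:rho} with $L<2K$. For $L\ge2K$, apply the hypothesis with a power of two $L'\in(L/4K,L/2K]$. Then $Ke^{KL'}\le e^L$ and $L'\gamma(nL'^2)\le(4K)^{2\kappa}L\gamma(nL^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(ii)}\label{sec:nec}

By (F1), $T=O(\gamma)$. Fix $n$ and a power of two $L$, and put $N=nL^2$. Divide $A$ by $4\alpha(N)$ and $B$ by $4\beta(N)$, and rescale $T$ accordingly. Then
\begin{equation}\label{eq:norm}
s_m(A),\ s_m(B)\le\tfrac14(N/m)^\kappa\qquad(m\le N).
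\end{equation}
Put $\sigma=s_{n+1}(T)$ and $\tau=\tau_n(T)$. By Lemma~\ref{lem:crit}, it suffices to prove
\begin{equation}\label{eq:goal}
|\tau|\le Cn(L+e^{CL}\sigma).
\end{equation}

By spectral truncation, write $A=A_0+A_1$ with $\|A_0\|\le1/4$, $\operatorname{rank}A_1\le N$ and $s_m(A_1)\le s_m(A)$. Write $B=B_0+B_1$ likewise. Put $E=T-T_n$ and
\[
F=[A_0,B_0]-E=T_n-[A_1,B]-[A_0,B_1].
\]
Then $\operatorname{rank}F\le5N$ and $\Tr F=\tau$, so $|\tau|\le5N(1+\sigma)$. For any fixed $C_1$, this proves \eqref{eq:goal} when $\sigma\ge e^{-C_1L}$. We therefore assume $\sigma\le e^{-C_1L}$, where $C_1$ is large compared with the constants below, and prove that $|\tau|\le CN/L$.

\medskip\noindent\emph{Step 1: a determinant that detects $\tau$.}
Write $\{X,Y\}=XYX^{-1}Y^{-1}$. For invertible $X,Y$ whose difference has finite rank, put $\det(X:Y)=\det(XY^{-1})$. The determinant is multiplicative and invariant under conjugation, so
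\begin{equation}\label{eq:det}
\det(X_1X_2:Y_1Y_2)=\det(X_1:Y_1)\det(X_2:Y_2).
\end{equation}
In particular, $\det(\{X_1,X_2\}:\{Y_1,Y_2\})=1$.

For $|z|,|w|\le1$, put
\[
g_0=I+zA_0,\qquad h_0=I+wB_0,\qquad f=I+zwEg_0^{-1}h_0^{-1}.
\]
Then $\|f-I\|\le2\sigma$ and $\{g_0,h_0\}=f+zwFg_0^{-1}h_0^{-1}$. The function
\[
d(z,w)=\det(\{g_0,h_0\}:f)=\det(I+zwFg_0^{-1}h_0^{-1}f^{-1})
\]
is holomorphic and zero-free near the closed bidisc, and $\log d=\tau zw+{}$terms of higher degree. Let $\mathbb E$ denote the mean over $|z|=|w|=1$. Then $\mathbb E\log|d|=0$ and $\mathbb E(\overline{zw}\log|d|)=\tau/2$. Hence
\begin{equation}\label{eq:tau}
|\tau|\le4\,\mathbb E\log^+|d|.
\end{equation}

\medskip\noindent\emph{Step 2: the operators $g=I+zA$ and $h=I+wB$.}
The quantity $\Pi_m(X)=s_1(X)\cdots s_m(X)=\|\Lambda^mX\|$ is submultiplicative. Put $G=g_0^{-1}g=I+zg_0^{-1}A_1$. The function $\det G$ is holomorphic near the closed disc and equals $1$ at $0$. So $g$ is invertible for all but finitely many $z$ on the unit circle, and $\mathbb E\log|\det G|\ge0$.

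Put $\omega_\pm=\sum_i\log^+s_i(G^{\pm1})$. By \eqref{eq:norm},
\[
\omega_+\le\sum_{i\le N}\log\bigl(1+(N/i)^\kappa\bigr)\le CN.
\]
Since $\omega_+-\omega_-=\log|\det G|$, also $\mathbb E\,\omega_-\le CN$. Define $\omega'_\pm$ in the same way from $h$, and put
\[
\nu=\nu(z,w)=N+\lceil\omega_++\omega_-+\omega'_++\omega'_-\rceil.
\]
Since $\Pi_m(g^{\pm1})\le(4/3)^me^{\omega_\pm}$, we have
\begin{equation}\label{eq:nu}
\mathbb E\,\nu\le CN,\qquad \Pi_m(g^{\pm1}),\ \Pi_m(h^{\pm1})\le e^{2m}\quad(m\ge\nu).
\end{equation}
From now on $|z|=|w|=1$ and $g,h$ are invertible.

\medskip\noindent\emph{Step 3: $[g^L,h^L]$ is close to rank $3N$.}
Let $l<L$ be a power of two. For $m\le N$, \eqref{eq:norm} gives
\[
s_m(g^l)\le\Pi_m(g)^{l/m}\le\bigl(C(N/m)^\kappa\bigr)^l.
\]
Take $m=\lceil N(l/L)^3\rceil$. Then $g^l$ lies within $\mu_l=(C(L/l)^{3\kappa})^l$ of an operator of rank at most $N(l/L)^3$. The same holds for $h^l$.

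The commutators $K_l=[g^l,h^l]$ satisfy
\[
K_{2l}=g^lh^lK_l+g^lK_lh^l+h^lK_lg^l+K_lh^lg^l.
\]
So if $K_l$ is within $\delta_l$ of rank $r_l$, then $K_{2l}$ is within $4\mu_l^2\delta_l$ of rank $4r_l+8N(l/L)^3$. Since $K_1=zwT$, we start with $r_1=n$ and $\delta_1=\sigma$. With $l$ running over the powers of two below $L$, we obtain
\[
r_L\le nL^2+2N\sum_l l/L\le3N,\qquad \delta_L\le\sigma L^2\prod_l\mu_l^2\le e^{CL}\sigma.
\]

Put $k=\{g^L,h^L\}=I+K_Lg^{-L}h^{-L}$. By \eqref{eq:nu}, $s_\nu(g^{-L}h^{-L})\le e^{4L}$. Therefore
\begin{equation}\label{eq:k}
s_{4\nu}(k)\le1+e^{CL}\sigma,\qquad \Pi_{4\nu}(k)\le e^{32L\nu}.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
We have the group identities
\[
\{x_1x_2,y\}=x_1\{x_2,y\}x_1^{-1}\{x_1,y\},\qquad \{x,y_1y_2\}=\{x,y_1\}y_1\{x,y_2\}y_1^{-1}.
\]
They express $\{g_0^L,h_0^L\}$ as a product of the $L^2$ conjugates of $\{g_0,h_0\}$ by $g_0^ih_0^j$, $0\le i,j<L$. Let $\tilde f$ be the same product with $f$ in place of $\{g_0,h_0\}$. Then $\|\tilde f^{-1}-I\|\le e^{CL}\sigma$.

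Put $X=k\tilde f^{-1}$. By \eqref{eq:det},
\[
\det X=\det(k:\{g_0^L,h_0^L\})\,\det(\{g_0^L,h_0^L\}:\tilde f)=d^{L^2}.
\]
Also $\operatorname{rank}(X-I)\le4LN+5NL^2\le9NL^2$, so at most $9NL^2$ singular values of $X$ exceed $1$. By \eqref{eq:k} and the smallness of $\sigma$,
\[
L^2\log|d|\le\log\Pi_{4\nu}(X)+9NL^2\log s_{4\nu}(X)\le CL\nu+9NL^2e^{CL}\sigma\le CL\nu.
\]
Now \eqref{eq:tau} and \eqref{eq:nu} give $|\tau|\le CN/L$. \qed

\section{Chains}\label{sec:chains}

An \emph{$(\alpha,\beta)$-chain} for an operator $M$ on $H_0$ consists of separable Hilbert spaces $H_k$ and operators $A_k:H_k\to H_{k+1}$, $B_k:H_{k+1}\to H_k$, $k\ge0$, such that
\[
M=B_0A_0,\qquad A_kB_k=B_{k+1}A_{k+1},\qquad \bigoplus_kA_k=O(\alpha),\qquad\bigoplus_kB_k=O(\beta).
\]
Call $M$ \emph{dissolvable} if it has both an $(\alpha,\beta)$-chain and a $(\beta,\alpha)$-chain.

\begin{lemma}\label{lem:chain}
\begin{enumerate}
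\item[(a)] If $M_+,M_-$ are dissolvable operators on the same space, then $(M_--M_+)\oplus0_{\ell^2}=[A,B]$ with $A=O(\alpha)$ and $B=O(\beta)$.
\item[(b)] If $M$ is dissolvable, so are $M^*$ and the restriction of $M$ to any closed invariant subspace.
\item[(c)] If $M$ is dissolvable and $E=O(\gamma)$, then $\begin{pmatrix}M&E\\0&0\end{pmatrix}$ is dissolvable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take an $(\alpha,\beta)$-chain $(H_k,A_k,B_k)$ for $M_+$ and a $(\beta,\alpha)$-chain $(H_k',A_k',B_k')$ for $M_-$. On
\[
\cdots\oplus H_2'\oplus H_1'\oplus H_0\oplus H_1\oplus H_2\oplus\cdots,
\]
let $A$ shift to the right by the maps $B_k'$ and $A_k$. Let $B$ shift to the left by the maps $A_k'$ and $B_k$. Then $[A,B]$ equals $M_--M_+$ on $H_0$ and vanishes on every other summand. Add a further zero summand if necessary.

(b) Taking adjoints turns an $(\alpha,\beta)$-chain for $M$ into a $(\beta,\alpha)$-chain for $M^*$. If $K_0$ is invariant for $M$, put $K_{k+1}=\overline{A_kK_k}$. By induction, $K_k$ is invariant for $B_kA_k$ and $B_kK_{k+1}\subset K_k$. So the chain restricts to these subspaces.

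(c) By symmetry it suffices to extend an $(\alpha,\beta)$-chain. Put $E_0=E$. Given a compact $E_k$ with values in $H_k$, write $E_k=\sum_ns_n(E_k)x_ny_n^*$. Factor it through $\ell^2$ as $E_k=U_kV_k$, where
\[
U_k=\sum_n2^{-\kappa k}\beta(n)\,x_ne_n^*,\qquad V_k=\sum_n\frac{2^{\kappa k}s_n(E_k)}{\beta(n)}\,e_ny_n^*.
\]
Put $E_{k+1}=A_kU_k$, which is $O(\gamma)$ and hence compact. The operators
\[
\tilde A_k=\begin{pmatrix}A_k&0\\0&V_k\end{pmatrix},\qquad \tilde B_k=\begin{pmatrix}B_k&U_k\\0&0\end{pmatrix}
\]
satisfy the algebraic identities of a chain for the extended operator.

By (F3), $\bigoplus U_k=O(\beta)$. Clearly $V_0=O(\alpha)$. Moreover
\[
s_n(E_{k+1})\le s_{\lceil n/2\rceil}(A_k)\,2^{-\kappa k}\beta(\lceil n/2\rceil),
\]
so $s_n(V_{k+1})\le4^\kappa s_n(A_k\oplus A_k)$. Hence $\bigoplus V_k=O(\alpha)$, and (F1) finishes the proof.
\end{proof}

\section{A model with prescribed partial traces}\label{sec:model}

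In this section and the next two, $T\ne0$ and $\rho_N(T)\le\gamma(N)$ for all $N$. Write $s_n=s_n(T)$ and $\tau_n=\tau_n(T)$, with $\tau_0=0$. Write the Schmidt expansion as $T=U\Sigma V^*$, where $\Sigma=\diag(s_n)$ on $\ell^2$ and $U,V$ are isometries.

\begin{proposition}\label{prop:model}
There are dissolvable operators $M_\pm$ on a Hilbert space $\cM$, and operators $X_0:H\to\cM$, $Y_0:\cM\to H$ of norm at most $C$, such that
\[
X_0TY_0=M_--M_+,\qquad |\tau_n-\Tr(T_nY_0X_0)|\le Cns_{n+1}\quad(n\ge1).
\]
\end{proposition}

The operators $M_\pm$ will be the backward shift written in two frames. The frames differ by an invertible matrix power series $\Theta$, and $\Theta'(0)$ carries the partial traces.

\begin{proof}
For $\omega\in\{\alpha,\beta,\gamma\}$, \eqref{eq:doubling} and the inequality $(y/m)^m\le e^{y-m}$ give
\begin{equation}\label{eq:power}
\left(\frac{\omega(2^jm^2)}{\omega(2^jy^2)}\right)^{n}\le e^{2\kappa(y-m)}\qquad(1\le m\le y,\ \ 0\le n\le m).
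\end{equation}

\medskip\noindent\emph{Step 1: parameters.}
For $j\ge0$, let $\cE_j=\operatorname{span}\{e_n:2^j\le n<2^{j+1}\}\subset\ell^2$. Put
\[
\sigma_j=s_{2^{j+1}-1},\qquad t_j=\tau_{2^{j+1}-2},\qquad d_j=2^{-j}(t_{j+1}-t_j),\qquad \gamma_j(n)=\gamma(2^jn^2).
\]
Then $t_0=0$ and $|d_j|\le2\sigma_j$. Define $\eps_j\in[0,1]$ and $L_j\in[1,\infty]$ by
\[
\eps_j=\sigma_j/\gamma(2^j)=e^{-20\kappa(L_j-1)}.
\]
Since $\eps_{j+1}\le2^\kappa\eps_j$, we have $L_{j+1}\ge0.9L_j$. So the numbers $N_j=2^jL_j^2$ satisfy $N_{j+1}\ge1.6N_j$.

Let $1\le n\le L_j$ be an integer. If $\eps_j>0$, then $n^{2\kappa}\le\eps_j^{-1/10}$ and $e^n\le e\,\eps_j^{-1/20}$. In all cases, therefore,
\begin{equation}\label{eq:small}
\sigma_j\le\eps_j^{9/10}\gamma_j(n),\qquad 2^{-j}|t_j|\le Cn\gamma_j(n)\qquad(1\le n\le L_j).
\end{equation}
The second inequality is \eqref{eq:crit} at rank $2^{j+1}-2$ with $L=n$.

\medskip\noindent\emph{Step 2: the series $\Theta$.}
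Write $P[n]$ for the $n$th coefficient of a formal power series $P$. Call $P$ \emph{$j$-tame} if $\|P[0]\|\le C$ and $\|P[n]\|\le(C\gamma_j(n))^n$ for $n\ge1$. By \eqref{eq:power}, sums and products of boundedly many $j$-tame series are $j$-tame. Changing $j$ by a bounded amount changes only the constant.

For $j\ge1$, put $u=\exp(2^{-j}t_jz)$ and
\[
\Delta_j=u^2I_{\cE_{j-1}}\oplus u^{-1}I_{\cE_j}.
\]
This is a direct sum of $2^{j-1}$ copies of $\diag(u,u^{-1},1)\diag(u,1,u^{-1})$. Expand each of the two factors by Whitehead's identity
\[
\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}=
\begin{pmatrix}1&u\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-u^{-1}&1\end{pmatrix}
\begin{pmatrix}1&u\\0&1\end{pmatrix}
\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
On the right side, replace $u^{\pm1}$ by their Taylor polynomials of degree $\lfloor L_j\rfloor$, making no change if $L_j=\infty$. By \eqref{eq:small} and $n!\ge(n/e)^n$, the resulting entries are $j$-tame. This turns $\Delta_j$ into an invertible series $\Omega_j$ on $\cE_{j-1}\oplus\cE_j$. Both $\Omega_j^{\pm1}$ are $j$-tame, have degree at most $6L_j$, and agree with $\Delta_j^{\pm1}$ in all degrees $\le L_j$.

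Define
\[
\Theta=(\Omega_1\oplus\Omega_3\oplus\cdots)\,(I_{\cE_0}\oplus\Omega_2\oplus\Omega_4\oplus\cdots).
\]
If $\sigma_j=0$, then $\Omega_j$ is diagonal. So we may restrict $\Theta$ to $\cE=\bigoplus_{\sigma_j>0}\cE_j$. From now on, block indices refer to these summands only.

Let $P$ be either $\Theta$ or $\Theta^{-1}$, with blocks $P_{ij}:\cE_j\to\cE_i$. Then $P_{ij}=0$ for $|i-j|>2$. Each $P_{ij}$ is $i$-tame and has degree at most $20L_{i+2}$. Also
\[
\Theta[0]=I,\qquad \Theta[1]=-\Theta^{-1}[1]=\bigoplus_jd_jI_{\cE_j}.
\]
Put $\eps_{ij}=\min(\eps_i,\eps_j)$. We claim that, for a constant $C_2$,
\begin{equation}\label{eq:coef}
\|P_{ij}[n]\|\le\eps_{ij}^{3/2}\,(C_2\gamma_i(n))^n\qquad(n\ge2).
\end{equation}
Let $|i-j|\le2$ and $l=\max(i,j)$, so that $\eps_l\le C\eps_{ij}$. There are three cases.
\begin{itemize}
\item If $n>L_l/2$, then $\eps_l^{-1}\le C^n$, and the claim follows from tameness.
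\item If $n\le L_l/2$ and $i\ne j$, then $P_{ij}[n]=0$. Indeed, each term of $P_{ij}$ contains an off-diagonal block of $\Omega_l^{\pm1}$.
\item If $n\le L_l/2$ and $i=j$, then $P_{jj}[n]=(\pm d_j)^nI/n!$. The claim follows from \eqref{eq:small}, because $9n/10\ge3/2$.
\end{itemize}

\medskip\noindent\emph{Step 3: weighted spaces.}
Put $b=2C_2$ and $x_i(m)=2^i(m+L_i)^2$. For $k,n\ge0$, put
\[
w_i(k,n)=\frac{\alpha(x_i(k+n))^k}{\bigl(b\,\gamma(x_i(k+n))\bigr)^n}.
\]
Let $\cG_k$ be the Hilbert space of families of formal series $f=(f_i)$ with
\[
f_i=\sum_{0\le n\le20L_{i+2}}f_i[n]z^n,\quad f_i[n]\in\cE_i,\qquad \|f\|^2=\sum_{i,n}w_i(k,n)^2\|f_i[n]\|^2<\infty.
\]
The space $\cG_0$ does not change when $\alpha$ and $\beta$ are interchanged. The evaluation $\ev f=f[0]$ is a contraction from $\cG_0$ to $\cE$.

Let $J_k:\cG_k\to\cG_{k+1}$ be the formal identity. Let $\partial_k:\cG_{k+1}\to\cG_k$ be the backward shift $\partial f=(f-f[0])/z$. By \eqref{eq:power} with $m=k+n+L_i$, their weights satisfy
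\[
\frac{w_i(k+1,n)}{w_i(k,n)}\le C\alpha(x_i(k+n)),\qquad
\frac{w_i(k,n)}{w_i(k+1,n+1)}\le C\beta(x_i(k+n)).
\]

We count the basis vectors of $\bigoplus_k\cG_k$ with $x_i(k+n)\le N$. Only indices $i$ with $N_i\le N$ occur. Each such $i$ contributes at most
\[
2^i\sqrt{N/2^i}\,\min\bigl\{\sqrt{N/2^i},\,21L_{i+2}\bigr\}\le C\min\bigl\{N,\sqrt{NN_{i+2}}\bigr\}.
\]
Use the first bound for the last two indices and the second for the others. Since $N_i$ grows geometrically, the total is at most $CN$. By (F2),
\begin{equation}\label{eq:shifts}
\bigoplus_kJ_k=O(\alpha),\qquad\bigoplus_k\partial_k=O(\beta).
\end{equation}

\medskip\noindent\emph{Step 4: a dissolvable triangular operator.}
Put $\Psi=(P-I)/z$. We first show that
\begin{equation}\label{eq:key}
\sum_{n\ge0}\frac{\|\Psi_{ij}[n]\|}{(b\,\gamma(x_i(k+n)))^n}\le C^{k+1}\eps_j\gamma(2^j).
\end{equation}
We may assume $|i-j|\le2$. The term $n=0$ is at most $2\sigma_j$. For $n\ge1$, \eqref{eq:power} gives
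\[
\gamma_i(n+1)^{n+1}\le\gamma(2^i)\gamma_i(n)^n\le\gamma(2^i)\,e^{2\kappa(k+L_i)}\gamma(x_i(k+n))^n.
\]
Also $e^{2\kappa L_i}\le C\eps_{ij}^{-1/10}$. By \eqref{eq:coef}, the $n$th term is thus at most $C^{k+1}2^{-n}\eps_{ij}\gamma(2^i)$. This proves \eqref{eq:key}.

Next put $y=2^j(k+1)^2$. For $|i-j|\le2$, \eqref{eq:doubling} and \eqref{eq:power} give
\[
\alpha(x_i(k+n))\le4^\kappa\alpha(y),\qquad \frac{\alpha(y)^{k+1}}{w_j(k+1,0)}\le e^{2\kappa L_j},\qquad \frac1{\alpha(y)}\le\frac{(k+1)^{2\kappa}}{\alpha(2^j)}.
\]
Hence
\[
\frac{\alpha(x_i(k+n))^k}{w_j(k+1,0)}\le\frac{C^{k+1}\eps_j^{-1/10}}{\alpha(2^j)}.
\]

Define $R_k:\cG_{k+1}\to\cG_k$ by $R_kf=\Psi\cdot f[0]$. By the last inequality and \eqref{eq:key}, the $(i,j)$ block of $R_k$ has norm at most $C^{k+1}\beta(2^j)$. There are only five nonzero block diagonals, and block column $j$ has rank at most $2^j$. Therefore $s_n(R_k)\le C_3^{k+1}\beta(n)$ for a constant $C_3\ge1$.

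Put $\lambda=2^\kappa C_3$. On the spaces $\cG_k\oplus\cG_k$, define
\[
A_k=\begin{pmatrix}\lambda^{-1}J_k&0\\0&J_k\end{pmatrix},\qquad
B_k=\begin{pmatrix}\lambda\partial_k&-\lambda^{-k}R_k\\0&\partial_k\end{pmatrix}.
\]
Then
\[
B_kA_k=\begin{pmatrix}\partial&-\lambda^{-k}\Psi\ev\\0&\partial\end{pmatrix},\qquad A_kB_k=B_{k+1}A_{k+1}.
\]
By \eqref{eq:shifts}, (F1) and (F3), this is an $(\alpha,\beta)$-chain for $B_0A_0$. That operator does not change when $\alpha$ and $\beta$ are interchanged, so it is dissolvable.

\medskip\noindent\emph{Step 5: the model.}
Put $\Psi^\pm=(\Theta^{\pm1}-I)/z$. By Step~4, the following operators on $\cG_0\oplus\cG_0$ are dissolvable:
\[
M_+(g,h)=(\partial g,\ \partial h-\Psi^+g[0]),\qquad M_-(g,h)=(\partial g-\Psi^-h[0],\ \partial h).
\]
Let $\cM=\{(g,h)\in\cG_0\oplus\cG_0:h=\Theta g\}$. This subspace is closed, because each coefficient of $\Theta g$ involves only finitely many coefficients of $g$. On $\cM$ we have
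\[
g[0]=h[0],\qquad \Theta\,\partial g=\partial h-\Psi^+g[0],\qquad\Theta^{-1}\partial h=\partial g-\Psi^-h[0].
\]
So $\cM$ is invariant for both operators. Their restrictions, still written $M_\pm$, are dissolvable by Lemma~\ref{lem:chain}(b). With $\ev(g,h)=g[0]$, we have
\[
M_--M_+=\Phi\ev,\qquad\text{where}\quad\Phi v=(-\Psi^-v,\Psi^+v).
\]
Here $\Phi v\in\cM$ because $-\Theta\Psi^-=\Psi^+$. Also $\ev\Phi=\Theta[1]$.

By \eqref{eq:key} with $k=0$, the blocks in column $j$ of $\Phi$ have norm at most $C\sigma_j$. Since $\Sigma\ge\sigma_j$ on $\cE_j$, we can write $\Phi=X'\Sigma|_{\cE}$ with $X':\cE\to\cM$ and $\|X'\|\le C$. Extend $X'$ by zero to $\ell^2$, and put $X_0=X'U^*$ and $Y_0=V\ev$. Then $X_0TY_0=M_--M_+$.

Finally, $\Tr(T_nY_0X_0)$ is the sum of the first $n$ diagonal entries of $\bigoplus_{j\ge0}d_jI_{\cE_j}$. Choose $j$ with $2^j\le n+1<2^{j+1}$. This sum differs from $t_j$ by at most $2^{j+1}\sigma_j\le4ns_{n+1}$. Since $n\le2^{j+1}-2\le2n$, we also have $|t_j-\tau_n|\le ns_{n+1}$.
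\end{proof}

\section{The theorem for $T\oplus0$}\label{sec:stable}

The first lemma is a quantitative form of a result of \cite{DFWW}.

\begin{lemma}\label{lem:dfww}
Let $\mu_m\downarrow0$, and let $R$ act on $\ell^2$. Suppose that for each $n\ge0$ there is $F_n$ of rank at most $n$ with $\|R-F_n\|\le C\mu_{n+1}$ and $|\Tr F_n|\le Cn\mu_{n+1}$. Then
\[
R=\sum_{i=1}^{24}[W_i,R_i],\qquad\|W_i\|\le1,\qquad s_m(R_i)\le C\mu_m.
\]
\end{lemma}

\begin{proof}
Write the real or imaginary part of $R$ as $\sum_m\lambda_mf_mf_m^*$, with $(f_m)_{m\ge1}$ orthonormal and $|\lambda_m|$ nonincreasing. The corresponding part of $F_n$ has rank at most $2n$. Hence $|\lambda_m|\le C\mu_{\lceil m/2\rceil}$. By (F4), the numbers $c_j=2^{-j}\sum_{m<2^{j+1}}\lambda_m$ satisfy $|c_j|\le C\mu_{2^j}$. Put $c_{-1}=0$.

The mean of $\lambda_m$ over the block $2^j\le m<2^{j+1}$ is $c_j-c_{j-1}/2$. Let $D$ equal $c_j$ on this block, and define $V_af_m=f_{2m+a}$ for $a=0,1$. The diagonal operator of block means is then $\sum_a[V_a^*,V_aD/2]$.

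After the mean is subtracted, each block has real entries with sum zero. Order them so that every partial sum is bounded by their largest modulus. The block is then the commutator of the backward shift with the forward shift weighted by these partial sums.

So $R$ is a sum of six commutators $[W,R']$ with $\|W\|\le1$ and $s_m(R')\le C\mu_{\lceil m/4\rceil}$. Split the Schmidt expansion of each $R'$ into four parts, according to the index modulo $4$.
\end{proof}

\begin{lemma}\label{lem:null}
Suppose that $\|Z\|\le C$ and $|\Tr(T_nZ)|\le Cns_{n+1}$ for all $n$. Then $Z=\sum_{i=1}^mY_iX_i$, where $m\le C$ and the operators $X_i:H\to G_i$, $Y_i:G_i\to H$ have norm at most $C$ and satisfy $X_iTY_i=0$.
\end{lemma}

\begin{proof}
Call $YX$ \emph{null} if $\|X\|,\|Y\|\le C$ and $XTY=0$. Write $Z\equiv Z'$ if $Z-Z'$ is a sum of at most $C$ null operators. The operators $(I-VV^*)Z$ and $VV^*Z(I-UU^*)$ are null. Replacing $Z$ by $V^*ZU$, we may therefore assume that $T=\Sigma$ on $\ell^2$. We use three rules, for operators of norm at most $C$.

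\begin{enumerate}
\item[(R1)] If $Q,Q'$ are disjoint coordinate projections, then $QZQ'$ is null.
\item[(R2)] Let $Q_a$ be boundedly many disjoint coordinate projections. Let $X_a=X_aQ_a$ map into a common space $G$, and let $Y_a=Q_aY_a$ be defined on $G$. If $\sum_aX_a\Sigma Y_a=0$, then $\sum_aY_aX_a\equiv0$.
\item[(R3)] Let $Z,Z'$ act on disjoint sets of coordinates. If a bijection $\pi$ between these sets carries $\Sigma Z$ to $\Sigma Z'$, then $Z\equiv Z'$.
\end{enumerate}
Rule (R1) holds because $Q'\Sigma Q=0$. For (R2), note that $(\sum Y_a)(\sum X_a)$ is null, as is $Y_bX_a$ for $a\ne b$. Rule (R3) is (R2) with $X_1$ the first coordinate projection, $Y_1=Z$, $X_2=-\pi^*$ and $Y_2=Z'\pi$.

For $1\le a\le49$, let $I_a=\{49m+a:m\ge0\}$. By (R1), discard the blocks of $Z$ between different classes. By (R3), move the block on $I_a$ to $I_1$ along $49m+a\mapsto49m+1$. This does not increase its norm, since $s_{49m+1}\ge s_{49m+a}$. Thus $Z\equiv Z'$, where $Z'$ acts on $I_1$.

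Index $I_1$ by $m\ge0$, and put $\mu_m=s_{49m+1}$. The hypothesis at rank $49(n+1)$ becomes
\[
\Bigl|\sum_{m=0}^n\mu_mZ'_{mm}\Bigr|\le C(n+1)\mu_{n+1}\qquad(n\ge0).
\]
In particular, $|\mu_0Z'_{00}|\le C\mu_1$. So we can discard the off-diagonal part of row and column $0$ by (R1), and move the $(0,0)$ entry to position $(1,1)$ by (R3). We obtain $Z\equiv Z''$, where $\|Z''\|\le C$ and $Z''$ acts on $G=\ell^2(I_1\setminus\{1\})$.

Let $\Lambda=\Sigma|_G=\diag(\mu_m)_{m\ge1}$. The operator $R=\Lambda Z''$ satisfies the hypothesis of Lemma~\ref{lem:dfww}, with $F_n$ consisting of its first $n$ rows. Hence
\[
\Lambda Z''=\sum_{i=1}^{24}[W_i,\ x_i\Lambda y_i],\qquad\|W_i\|,\|x_i\|,\|y_i\|\le C.
\]
For $a\ge2$ we have $s_{49(m-1)+a}\ge\mu_m$. So there are contractions $p_a:\ell^2(I_a)\to G$ and $q_a:G\to\ell^2(I_a)$ with $p_a\Sigma q_a=\Lambda$.

Apply (R2) with $X_1$ the projection onto $G$, $Y_1=Z''$, and
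\[
X_{2i}=-W_ix_ip_{2i},\quad Y_{2i}=q_{2i}y_i,\qquad X_{2i+1}=x_ip_{2i+1},\quad Y_{2i+1}=q_{2i+1}y_iW_i.
\]
With $D_i=y_iW_ix_i$, this gives
\[
Z''\equiv\sum_i\bigl(q_{2i}D_ip_{2i}-q_{2i+1}D_ip_{2i+1}\bigr).
\]
Each summand is $\equiv0$ by (R2), because $p_{2i}\Sigma q_{2i}D_i=p_{2i+1}\Sigma q_{2i+1}D_i$.
\end{proof}

\begin{proposition}\label{prop:stable}
We have $T\oplus0_{\ell^2}=[A,B]$ with $A=O(\alpha)$ and $B=O(\beta)$.
\end{proposition}

\begin{proof}
Take $X_0,Y_0,M_\pm$ from Proposition~\ref{prop:model}, and apply Lemma~\ref{lem:null} to $Z=I-Y_0X_0$. Let $X$ be the column $(X_i)_{i=0}^m$ and $Y$ the row $(Y_i)_{i=0}^m$. Then $YX=I$. The block matrix $XTY$ has entries $O(\gamma)$ and diagonal $(M_--M_+,0,\dots,0)$.

Write $XTY=\tilde M_--\tilde M_+$. Here $\tilde M_-$ is upper triangular with diagonal $(M_-,0,\dots,0)$, and $\tilde M_+$ is lower triangular with diagonal $(M_+,0,\dots,0)$. Both are dissolvable, by Lemma~\ref{lem:chain}(b) and $m$ applications of Lemma~\ref{lem:chain}(c). So Lemma~\ref{lem:chain}(a) gives the required factors for $XTY\oplus0_{\ell^2}$.

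The map $(h,k)\mapsto Xh+k$ on $H\oplus\ker Y$ has inverse $f\mapsto(Yf,f-XYf)$. Both maps have norm at most $C$, and they make $T\oplus0_{\ker Y}$ similar to $XTY$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(i)}\label{sec:remove}

If $T$ has finite rank, it is unitarily equivalent to $T\oplus0$, and Proposition~\ref{prop:stable} applies. Assume that $T$ has infinite rank.

\begin{lemma}\label{lem:buffer}
Given any numbers $\eta_n>0$, there are an operator $S$ with $\|S^{\pm1}\|\le C$ and an orthonormal sequence $(p_n)$ such that $\hat T=S^{-1}TS$ has the following properties.
\begin{enumerate}
\item[(a)] $\langle\hat Tp_n,p_n\rangle=0$ and $\|\hat Tp_n\|,\|\hat T^*p_n\|\le\eta_n$.
\item[(b)] The compression $T'$ of $\hat T$ to $H'=\{p_1,p_2,\dots\}^\perp$ has an infinite-dimensional reducing null space.
\end{enumerate}
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
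\emph{A two-dimensional move.} Let $F$ be a finite-dimensional subspace. The compression of $T$ to $(F+TF+T^*F)^\perp$ is nonzero. So this space contains a unit vector $u$ with $a=\langle Tu,u\rangle\ne0$. By compactness it also contains a unit vector $v\perp u,Tu,T^*u$ such that $b=\langle Tv,v\rangle$ satisfies $|b|\le|a|/2$.

The compression of $T$ to $W=\operatorname{span}\{u,v\}$ is $\diag(a,b)$. Given $|c|\le|a|$, put
\[
t=\frac{c-b}{a-b},\qquad S_W=\begin{pmatrix}1&1\\t-1&t\end{pmatrix}.
\]
Then $|t|\le3$ and $\det S_W=1$. The $(u,u)$ entry of $S_W^{-1}\diag(a,b)S_W$ is $c$.

\emph{First similarity.} Make this move infinitely often with $c=0$, each time taking $F$ to be the span of the earlier planes $W$. Conjugate $T$ by $\bigoplus S_W\oplus I$. The new operator has zero compression to the closed span $K$ of the vectors $u$. Replace $T$ by this operator.

\emph{Second similarity.} Fix numbers $\eta_i'>0$. At stage $i$ make the following choices.
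\begin{itemize}
\item Choose a finite-dimensional $F_i$ that contains all vectors chosen at earlier stages, such that $T$ and $T^*$ have norm at most $\eta_i'$ on $F_i^\perp$.
\item Choose $W_i\perp F_i$, with $u_i$ and $a_i$ as in the move.
\item Choose a finite-dimensional $F_i'\supset F_i+W_i$ such that $T$ has norm at most $|a_i|/2$ on $F_i'^\perp$.
\item Choose a unit vector $x_i\in K$ orthogonal to $F_i'+TF_i'+T^*F_i'$, and a basis of $V_i=\operatorname{span}\{Tx_i,T^*x_i\}$.
\end{itemize}
Then $V_i\perp K+F_i'$. All the spaces $W_i$, $\mathbb Cx_i$, $V_i$ are mutually orthogonal. The trace of the compression of $T$ to $V_i$ has modulus at most $|a_i|$. Make the move on $W_i$ with $c$ equal to minus this trace, and let $\hat T$ be the conjugate of $T$ by $\bigoplus S_{W_i}\oplus I$.

The compression of $\hat T$ to $P_i=V_i\oplus\mathbb Cu_i$ has trace zero, so it has zero diagonal in some orthonormal basis of $P_i$. List these bases in order as $(p_n)$. Both $\hat T$ and $\hat T^*$ have norm at most $C\eta_i'$ on $P_i$, and $1\le\dim P_i\le3$. So (a) holds for a suitable choice of the $\eta_i'$. Finally, $x_i\in H'$ and $\hat Tx_i,\hat T^*x_i\in V_i\perp H'$. This gives (b).
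\end{proof}

Apply the lemma with numbers $\eta_n$ to be fixed below. The singular values of $\hat T$ and $T$ are comparable. By (F4), $|\tau_n(\hat T)-\tau_n(T)|\le Cns_{n+1}(T)$. So $\hat T$ satisfies \eqref{eq:crit} up to a constant factor.

Put $H^{(n)}=H'\oplus\operatorname{span}\{p_1,\dots,p_{n-1}\}$. By (a),
\[
\hat T=(T'\oplus0)+\sum_nR_n,\qquad R_n=\xi_np_n^*+p_n\zeta_n^*,
\]
where $\xi_n,\zeta_n\in H^{(n)}$ have norm at most $\eta_n$. Each $R_n$ has rank at most $2$ and trace zero.

Take the $\eta_n$ so small that $\sum_{k>n}\|R_k\|\le\frac12s_{3n+1}(\hat T)$ for all $n\ge1$. This can be arranged in advance, because $s_m(\hat T)\ge s_m(T)/C>0$. The operator $F=(T'_n\oplus0)+R_1+\dots+R_n$ has rank at most $3n$ and trace $\tau_n(T')$. Also
\[
s_{3n+1}(\hat T)\le\|\hat T-F\|\le s_{n+1}(T')+\tfrac12s_{3n+1}(\hat T).
\]
Hence $s_{3n+1}(\hat T)\le2s_{n+1}(T')$, and (F4) gives
\[
|\tau_n(T')-\tau_{3n}(\hat T)|\le24ns_{n+1}(T').
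\]
Lemma~\ref{lem:crit} now shows that $\rho_N(T')\le C\gamma(N)$. By (b) and Proposition~\ref{prop:stable},
\[
T'=[A',B'],\qquad s_n(A')\le C_4\alpha(n),\qquad s_n(B')\le C_4\beta(n),
\]
where $C_4$ does not depend on the $\eta_n$.

The numbers $\delta_n=(2+1/n)C_4\alpha(n)$ are strictly decreasing. For each $n$, write $A'=F+G$ with $\operatorname{rank}F<n$, $\|F\|\le C_4\alpha(1)$ and $\|G\|\le\delta_n/2$. The function $\det(I-(z-G)^{-1}F)$ is holomorphic for $|z|>\delta_n/2$ and tends to $1$ at infinity. By the maximum principle, it has modulus at least $1$ at some $z_n$ with $|z_n|=\delta_n$.

Fewer than $n$ singular values of $I-(z_n-G)^{-1}F$ exceed $1$, and each is at most $1+\alpha(1)/\alpha(n)$. It follows that
\[
\|(z_n-A')^{-1}\|\le\frac2{\delta_n}\Bigl(1+\frac{\alpha(1)}{\alpha(n)}\Bigr)^n.
\]
Put $A=A'\oplus\diag(z_n)$, so that $A=O(\alpha)$. The resolvent $Q_n=(A|_{H^{(n)}}-z_n)^{-1}$ has norm at most a number $\Gamma_n$ that depends only on $n$, $\alpha$ and $C_4$. We may therefore also require in advance that $2\Gamma_n\eta_n\le2^{-n}\beta(n)$.

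Put
\[
B_n=(Q_n\xi_n)p_n^*-p_n(Q_n^*\zeta_n)^*.
\]
Then $[A,B_n]=R_n$, $\operatorname{rank}B_n\le2$ and $\|B_n\|\le2^{-n}\beta(n)$. So $B=(B'\oplus0)+\sum_nB_n$ is $O(\beta)$, and $[A,B]=\hat T$. Conjugating by $S$ completes the proof. \qed

\section{Proofs of the corollaries}\label{sec:cor}

We may assume $T\ne0$. For a nonzero sequence $x_n\downarrow0$ and $a>0$, put
\[
x^\sharp(t)=\sup_kx_k\min\{1,(k/t)^a\}.
\]
This function is positive, nonincreasing and tends to $0$. Moreover $x^\sharp(n)\ge x_n$, and $t^ax^\sharp(t)$ is nondecreasing. If $ar>1$, then
\[
x^\sharp(n)^r\le C_{a,r}\,n^{-ar}\sum_{i\le n}i^{ar-1}x_i^r.
\]
Summing over $n$ gives
\begin{equation}\label{eq:hardy}
\|(x^\sharp(n))\|_{\ell^r}\le C_{a,r}\|x\|_{\ell^r}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Take $x_n=s_n(T)$, $a=1/2$ and $\gamma=x^\sharp$. Then $\gamma(n)=\hat s_n$, and
\[
\frac{|\tau_n(T)|}n\le\frac1n\sum_{k\le n}\sqrt{n/k}\,\gamma(n)\le2\gamma(n)\le2L\gamma(nL^2).
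\]
So $\rho_N(T)\le3\gamma(N)$. Apply Theorem~\ref{thm:main}(i) to $T/3$ with $\kappa=1$, $\alpha=\gamma^\theta$ and $\beta=\gamma^{1-\theta}$. The remark about $r>2$ after the corollary follows from \eqref{eq:hardy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schatten}]
Use $a=\kappa=\max(1,2/r)$, $\gamma=x^\sharp$, $\alpha=\gamma^{r/p}$ and $\beta=\gamma^{r/q}$. If $\rho(T)\in\ell^r$, take $x=\rho(T)$, and apply Theorem~\ref{thm:main}(i) and \eqref{eq:hardy}.

Conversely, let $T=[A,B]$, scaled so that $\|A\|_p=\|B\|_q=1$. Take $x_n=(s_n(A)^p+s_n(B)^q)^{1/r}$, omitting a term whose exponent is infinite. Apply Theorem~\ref{thm:main}(ii) and \eqref{eq:hardy}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ideals}]
Here constants may depend on the operators. We have
\[
x^\sharp(n)\le2^a\sum_{j\ge0}2^{-ja}x_{\lceil n/2^j\rceil}.
\]
If $\diag x\in\mathcal I$, the quasi-norm of $\diag(x_{\lceil n/2^j\rceil})$ grows at most exponentially in $j$. By completeness, $\diag(x^\sharp(n))\in\mathcal I$ for large $a$.

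Thus any finitely many operators of $\mathcal I$ and $\mathcal J$ are $O(\alpha)$ and $O(\beta)$ respectively, for a pair as in Theorem~\ref{thm:main} with $\diag\alpha(n)\in\mathcal I$ and $\diag\beta(n)\in\mathcal J$. (If $\mathcal J=B(H)$, take $\beta=1$.) By (F1), each element of $\mathcal{IJ}$ is $O(\alpha\beta)$ for some such pair. The first assertion now follows from Theorem~\ref{thm:main}.

Let $T$ be a finite sum of commutators, and choose such a pair for all the factors. Theorem~\ref{thm:main}(ii) and (F4) give $T=O(\gamma)$ and $|\tau_n(T)|\le Cn\gamma(n)$. For an orthonormal basis $(e_n)$, put
\[
Q=K\sum_n\gamma(n)e_{2n}e_{2n-1}^*.
\]
Then $\tau_n(Q)=0$, so $Q$ is a single commutator by Theorem~\ref{thm:main}(i). For large $K$,
\[
s_n(T+Q)\ge s_{2n-1}(Q)-s_n(T)\ge\gamma(n).
\]
By (F4), $|\tau_n(T+Q)|\le Cn\gamma(n)\le Cns_{n+1}(T+Q)$. By Lemma~\ref{lem:crit} and Theorem~\ref{thm:main}(i), $T+Q$ is also a single commutator. Hence $T=(T+Q)-Q$ is a sum of two.
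\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
(a) Here $\tau_n\to\Tr T\ne0$. A term of the supremum in \eqref{eq:rho} can be positive only if $L\le Cn^\theta$, and it is then at most $C/(nL)$. For such a term,
\[
(nL)^{1+2\theta}=(nL^2)^{1+\theta}\,n^\theta/L\ge N^{1+\theta}/C.
\]
For a matching lower bound, take $L=\lceil cn^\theta\rceil$ with $c$ small, and take the least $n$ with $nL^2\ge N$. Hence
\[
\rho_N(T)\asymp N^{-(1+\theta)/(1+2\theta)},
\]
and Corollary~\ref{cor:schatten} applies.

(b) Put $d_n=1/\bigl(n(\log n)^2(\log\log n)^2\bigr)$ for $n\ge16$, and let
\[
T=\diag\Bigl(-\sum_nd_n,\ d_{16},\ d_{17},\ \dots\Bigr).
\]
Weiss \cite{We} proved that an operator of this form, with $d_n\downarrow0$, is a finite sum of commutators of Hilbert--Schmidt operators if and only if $\sum d_n\log n<\infty$. This condition holds here. By Corollary~\ref{cor:ideals}, $T$ is a sum of two such commutators.

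For large $n$,
\[
|\tau_n|\asymp\frac1{\log n\,(\log\log n)^2},\qquad \frac{|\tau_n|}{ns_{n+1}}\asymp\log n.
\]
Taking $L=\lfloor\frac12\log\log N\rfloor$ and $n=\lceil N/L^2\rceil$ in \eqref{eq:rho} gives, for large $N$,
\[
\rho_N(T)\ge\frac{c}{N\log N\,\log\log N}.
\]
So $\rho(T)\notin\ell^1$. By Corollary~\ref{cor:schatten}, $T$ is not a single commutator of Hilbert--Schmidt operators.
\end{proof}

\end{document}
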